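\documentclass[12pt,oneside]{amsart}

\usepackage{amssymb,latexsym,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=red}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\newcommand{\Prob}{\mathsf P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\kappa}{\varkappa}

\begin{document}

\title[The affine plank conjecture up to a polylogarithmic factor]{Bang's affine plank conjecture up to a polylogarithmic factor}
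\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bang conjectured in 1951 that the relative widths of planks covering a convex body add up to at least $1$. We prove this up to a polylogarithmic factor: for every convex body in $\R^d$ the sum is at least $c(\log d)^{-15/2}$, with an absolute constant $c>0$. The best bound in the literature is $2/(1+\sqrt d)$. As a corollary, any $n$ hyperplanes miss a homothetic copy of the body that lies inside it and has ratio at least $cn^{-1}(\log n)^{-15/2}$.

The main step is a version of Bang's lemma that controls the uncovered point in the supremum norm. The point is found by maximizing Bang's functional with a random center and a correcting term. The correcting term is obtained from linear programming duality and an inequality for stationary Markov chains.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{plank} in $\R^d$ is the closed region between two distinct parallel hyperplanes, and its \emph{width} is the distance between them. Answering a question of Tarski, Bang \cite{bang1951} proved that \emph{planks covering a convex body have total width no smaller than the minimal width of the body.} In the same paper he asked for a stronger statement, one that does not depend on the Euclidean structure. The \emph{relative width} of a plank with respect to a convex body $K$ is its width divided by the distance between the two supporting hyperplanes of $K$ parallel to it.

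\begin{conjecture}[Bang, \cite{bang1951}]
\label{conjecture:affine}
If finitely many planks cover a convex body $K\subset\R^d$ then the sum of their relative widths is at least $1$.
\end{conjecture}

Ball \cite{ball1991} proved the conjecture for centrally symmetric bodies, and a short proof of his theorem was recently given by Akopyan and Polyanskii \cite{ap2026}. Without symmetry the conjecture is open even in the plane. Ball's theorem, applied to a symmetric body inscribed in $K$, gives the lower bound $2/(1+d)$. Bakaev and Yehudayoff \cite{by2026} improved this to $2/(1+\sqrt d)$ by putting $K-K$ in John's position. We refer to \cite{by2026} and the survey \cite{verreault2022} for the history of the problem.

For the Euclidean ball and the sphere much more is known, thanks to the polynomial approach of Ortega-Moreno \cite{ortega2021} and Zhao \cite{zhao2022}. In particular, Glazyrin, Karasev, and Polyanskii \cite{gkp2023} found a point of the ball far from the zero set of a given polynomial. They maximize the absolute value of the polynomial times a radial multiplier, which keeps the maximum in the right region. We also look for an uncovered point as the maximum of a suitably corrected function. For a general body we have no formula for the correction, but we can show that one exists. This leads to the main result.

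\begin{theorem}
\label{theorem:main}
There is an absolute constant $c>0$ such that, whenever $n\ge2$ planks cover a convex body $K\subset\R^d$, $d\ge 2$, the sum of their relative widths is at least
\[
\frac{c}{\bigl(\log\min\{d,n\}\bigr)^{15/2}}.
\]
\end{theorem}

Extending an observation of Davenport about the cube, Ball \cite{ball1991} showed that for any $n$ hyperplanes a symmetric body contains a homothetic copy of itself of ratio $\frac1{n+1}$ whose interior misses all of them. Equally spaced parallel hyperplanes show that no convex body admits a larger ratio. Theorem~\ref{theorem:main} gives nearly this ratio for all bodies in all dimensions.

\begin{corollary}
\label{corollary:davenport}
There is an absolute constant $c>0$ such that, for any $n\ge2$ hyperplanes, every convex body $K\subset\R^d$ contains a translate of $\frac{c}{n(\log n)^{15/2}}K$ that meets none of them.
\end{corollary}

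Let us explain where the difficulty lies. For the $k^{\text{th}}$ plank choose a chord $o_k+[-v_k,v_k]$ of $K$ joining the two supporting hyperplanes parallel to the plank. Ball's argument finds an uncovered point $o+\sum x_kv_k$ near any prescribed center $o$, with a bound on a weighted Euclidean norm of $(x_k)$. This is enough when all the chords have a common midpoint. In general we only know that $K$ contains the Minkowski combinations $\sum\lambda_k(o_k+[-v_k,v_k])$ with $\lambda_k\ge0$ and $\sum\lambda_k=1$. The center of such a set depends on the $\lambda_k$, so they have to be chosen first, and then \emph{every} coordinate of the uncovered point has to be bounded. The next theorem provides bounds of this kind.

\begin{definition}
A symmetric operator $T$ on $\R^d$ is \emph{dyadic} if its eigenvalues belong to $\{1,\frac12,\frac14,\dots\}$. For an eigenvalue $t$, we denote by $E_t$ its eigenspace, by $P_t$ the orthogonal projection onto $E_t$, and put $\Pi_t=\sum_{t'\ge t/2}P_{t'}$.
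\end{definition}

\begin{theorem}
\label{theorem:euclidean}
There are absolute constants $c,C>0$ such that the following holds. Let $N\ge\max\{d,2\}$ and let $T$ be a dyadic operator on $\R^d$ with all eigenvalues at least $1/N$. Assume that finitely many planks with unit normals $h_k$ and widths $2\delta_k$ satisfy
\begin{equation}
\label{equation:hypothesis}
\sum_k\delta_k\frac{\ip{h_k}{v}^2}{|\Pi_th_k|}\le\frac{c\,t\,|v|^2}{(\log N)^6}
\quad\text{for all eigenvalues $t$ and all $v\in E_t$,}
\end{equation}
where the terms with $\Pi_th_k=0$ are omitted. Then for any $a_1,\dots,a_N\in\R^d$ there exists $\xi\in\R^d$ such that $T\xi$ lies in none of the planks and
\[
|\ip{\xi}{a_j}|\le C\sqrt{\log N}\,|a_j|\quad\text{for all } j.
\]
\end{theorem}

The case when $T$ is the identity is already a plank theorem for the cube. We write $h\otimes h$ for the operator $x\mapsto\ip{x}{h}h$.

\begin{corollary}
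\label{corollary:cube}
If finitely many planks with unit normals $h_k$ and widths $2\delta_k$ cover the cube $[-1,1]^d$, $d\ge2$, then the largest eigenvalue of $\sum_k\delta_k\,h_k\otimes h_k$ is at least $c(\log d)^{-13/2}$, with an absolute constant $c>0$.
\end{corollary}

Bang's theorem only says that the trace of this operator is at least $1$. The covering by a single plank shows that the corollary is tight up to the logarithmic factor.

\begin{remark}
We do not prove Conjecture~\ref{conjecture:affine} itself, nor a bound independent of the dimension. The exponent $15/2$ is not optimized. However, our uncovered point stays close to a Gaussian random point, and the largest of $d$ independent Gaussian coordinates has order $\sqrt{\log d}$. Removing all the logarithms would therefore need another idea.
\end{remark}

\section{Proofs of the results about convex bodies}

In this section we take Theorem~\ref{theorem:euclidean} for granted. The idea of adapting the Euclidean structure to the planks is due to Ball \cite{ball1991}; see also \cite{ap2026}. In those papers the structure solves an extremal problem. We obtain ours from a fixed point, which allows us to impose \eqref{equation:hypothesis}.

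\begin{proof}[Proof of Theorem \ref{theorem:main}]
Denote the relative widths by $\rho w_1,\dots,\rho w_n$, where $\sum w_k=1$. Choose the chords $o_k+[-v_k,v_k]\subset K$ as in the introduction. Let $H$ be the linear span of the $v_k$, and put $d'=\dim H$ and $N=4\min\{d,n\}^2\ge 4d'^2$. Endow $H$ with the inner product for which
\[
\sum_kw_k\,v_k\otimes v_k=I.
\]
For any $o\in\R^d$, the point $o+x$ with $x\in H$ lies in the $k^{\text{th}}$ plank if and only if $|\ip{f_k}{x}-b_k|\le\rho w_k$. Here the number $b_k$ depends on $o$, while the vector $f_k\in H$ does not and satisfies $\ip{f_k}{v_k}=1$.

Let $\mathcal M$ be the compact convex set of symmetric operators $M$ on $H$ with $\tr M=1$ and $M\succeq\frac1{2d'}I$. For $M\in\mathcal M$ put
\[
h_k=\frac{M^{-1/2}f_k}{|M^{-1/2}f_k|},\qquad \omega_k=\frac{w_k}{|M^{-1/2}f_k|}.
\]
Since $1=\ip{f_k}{v_k}\le|M^{-1/2}f_k|\,|M^{1/2}v_k|$, we have
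\begin{equation}
\label{equation:omega}
\sum_k\omega_k\le\sum_kw_k|M^{1/2}v_k|\le\Bigl(\sum_kw_k\ip{Mv_k}{v_k}\Bigr)^{1/2}=1.
\end{equation}
Let $t$ run over those of the numbers $1,\frac12,\frac14,\dots$ that are at least $\frac1{2d'}$. There are $S\le2\log N$ of them. Fix continuous functions $\chi_t:[0,1]\to[0,1]$ equal to $0$ on $[0,t/4]$ and to $1$ on $[t/2,1]$, and define
\[
A(M)=\frac1{2S}\sum_t\sum_k\omega_k\,\frac{\chi_t(M)h_k\otimes\chi_t(M)h_k}{|\chi_t(M)h_k|},
\]
where a term with zero denominator is zero. This positive semidefinite operator depends on $M$ continuously, and $\tr A(M)\le\frac12$ by \eqref{equation:omega}. Hence
\[
M\mapsto A(M)+\frac{1-\tr A(M)}{d'}\,I
\]
is a continuous map of $\mathcal M$ to itself. From now on $M$ is its fixed point, given by Brouwer's theorem. In particular, $A(M)\preceq M$.

Round every eigenvalue of $M$ up to a power of two. We get a dyadic operator $T$ that commutes with $M$ and satisfies $M\preceq T\preceq2M$. The operator $\chi_t(M)$ is the identity on $E_t$, and $|\chi_t(M)h|\le|\Pi_th|$ for all $h$. Therefore, for $v\in E_t$,
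\begin{equation}
\label{equation:position}
\sum_k\omega_k\frac{\ip{h_k}{v}^2}{|\Pi_th_k|}\le2S\ip{A(M)v}{v}\le2St|v|^2.
\end{equation}

Now we choose a Minkowski combination of the chords. By Carath\'eodory's theorem in the space of symmetric operators, $I=\sum_{j\in J}\mu_j\,v_j\otimes v_j$ for a set $J$ of at most $N$ indices and positive $\mu_j$ with $\sum\mu_j=1$. Put $a_j=TM^{-1/2}v_j$. Then
\[
\Bigl(\sum_j\mu_j|a_j|\Bigr)^2\le\sum_j\mu_j|a_j|^2=\tr(T^2M^{-1})\le4,
\]
so there are numbers $\lambda_j\ge\mu_j|a_j|/2$ with $\sum_{j\in J}\lambda_j=1$. With $o=\sum_j\lambda_jo_j$, convexity gives
\[
o+\sum_j\lambda_j[-v_j,v_j]\subset K.
\]

Let $R=C\sqrt{\log N}$, with $C$ from Theorem~\ref{theorem:euclidean}, and consider the affine map
\[
\Psi:H\to\R^d,\qquad\Psi(x)=o+\frac1{2R}M^{-1/2}x.
\]
If $|\ip{\xi}{a_j}|\le R|a_j|$ for all $j\in J$ then
\[
\Psi(T\xi)=o+\frac1{2R}\sum_j\mu_j\ip{\xi}{a_j}v_j\in K,
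\]
so $T\xi$ lies in the preimage of one of the planks. These preimages are planks in $H$ with unit normals $h_k$ and half-widths $\delta_k=2R\rho\,\omega_k$. By Theorem~\ref{theorem:euclidean} they must violate \eqref{equation:hypothesis}. In view of \eqref{equation:position}, this means that $4RS\rho>c(\log N)^{-6}$. Thus $\rho$ is at least an absolute constant times $(\log N)^{-15/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:davenport}]
The case $d=1$ is clear. Let $d\ge2$ and $0<\lambda\le\frac12$. For every $x\in(1-\lambda)K$ we have $x+\lambda K\subset K$. The points $x$ for which $x+\lambda K$ meets a given hyperplane form a plank of relative width $\frac{\lambda}{1-\lambda}\le2\lambda$ with respect to $(1-\lambda)K$. If $2\lambda n$ is smaller than the bound of Theorem~\ref{theorem:main} then these $n$ planks do not cover $(1-\lambda)K$.
\end{proof}

\section{Proofs of the Euclidean results}
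\label{section:euclidean}

Write the planks as $\{|\ell_k|\le\delta_k\}$, where $\ell_k$ is an affine function with gradient $h_k$. One way to phrase the argument of Bang \cite{bang1951} is that every point of maximum of
\[
\sum_k\delta_k|\ell_k(x)|-\frac12|x-o|^2
\]
avoids the interiors of the planks. The displacement of this point from the center $o$ equals the gradient of the sum, and we have to bound it in many directions at once. The plan is as follows.

\begin{itemize}
\item Take the random center $o=Tg$, where $g$ is a standard Gaussian vector. The point of maximum is an expanding function of the center, so it is unlikely to be close to many planks with independent normals. This bounds a quantity that we call the defect of the point in terms of its displacement.

\item Subtract from the functional a correcting term, which does not depend on $g$ and almost cancels the gradient of the sum. This bounds the displacement in terms of the defect.

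\item The first bound survives the correction, and the two bounds together force the displacement to be small.

\item Remove the dependence on the number of planks by random sampling.
\end{itemize}

We now fix the setting for Lemmas~\ref{lemma:random}, \ref{lemma:correction}, and \ref{lemma:contact}. Let $L\ge10$ and
\[
\alpha=\tfrac12L^{-3/2},\qquad\gamma=c_0L^{-6},
\]
where the absolute constant $c_0\in(0,1)$ is chosen at the end of Section~\ref{section:correction}. Let $T$ be a dyadic operator with at most $L$ distinct eigenvalues, all of them at least $e^{-L}$. Consider a convex function
\[
V(x)=\sum_k\theta_k|\ell_k(x)|,
\]
where $\theta_k>0$, the affine functions $\ell_k$ have unit gradients $h_k$, and
\begin{equation}
\label{equation:small}
\sum_k\theta_k\frac{\ip{h_k}{v}^2}{|\Pi_th_k|}\le\gamma t|v|^2\quad\text{for all $t$ and all $v\in E_t$.}
\end{equation}
Finally, let $\mathcal A$ be a set of at most $e^L$ vectors that contains all the $h_k$ and the standard basis of $\R^d$.

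Summing \eqref{equation:small} over an orthonormal eigenbasis of $T$, and also applying it to $v=P_th_k$ and summing the resulting bounds $\theta_k|P_th_k|^2\le\gamma t$ over $t$, we get
\begin{equation}
\label{equation:theta}
\Theta:=\sum_k\theta_k\le\gamma d\qquad\text{and}\qquad\theta_k\le2\gamma.
\end{equation}
The function $V$ is $\Theta$-Lipschitz, and $\Theta\le d\le e^L$.

Call a subspace \emph{admissible} if, for some $t$, it is spanned by a subset of $P_t\mathcal A$. The zero subspace and all the $E_t$ are admissible. The number of admissible subspaces of dimension $j\ge1$ is at most $Le^{Lj}\le e^{2Lj}$. For $v\in E_t$, let $\rk v$ be the least dimension of an admissible subspace containing $v$. This function is subadditive on $E_t$. The orthogonal projection onto a subspace $F$ is denoted by $P_F$.

Call $x$ a \emph{contact point} of $V$ if there is a vector $z$ such that
\[
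V(x+w)\le V(x)+\ip{z}{w}+|w|^2\quad\text{for all }w\in\R^d.
\]
Since $V$ is convex, it is then differentiable at $x$ and $z=\nabla V(x)$. For any $x$, the second difference
\begin{equation}
\label{equation:difference}
D_x(w)=\frac{V(x+w)+V(x-w)}2-V(x)=\sum_k\theta_k\bigl(|\ip{h_k}{w}|-|\ell_k(x)|\bigr)_+
\end{equation}
is an even convex function of $w$. At a contact point $D_x(w)\le|w|^2$. The next definition measures how far a much better estimate is from being true. It involves the absolute constants $C_1=37+100e^{10}$ and $C_0=8C_1$.

\begin{definition}
The \emph{defect} of a point $x$ is the least number $r(x)\ge0$ such that, for all $t$ and all nonzero $v\in E_t$,
\begin{align}
|\ip{x}{v}|&\le\tfrac1{16}|v|^2+C_0W(x,v),\label{equation:defect1}\\
D_x(v)&\le C_0\gamma|v|^2+C_0W(x,v),\label{equation:defect2}
\end{align}
where $W(x,v)=t^2\bigl(L\rk v+r(x)\bigr)$. We also put $W(x,0)=0$.
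\end{definition}

For $v\in E_t$ we have $|\ip{x}{v}|\le\frac1{16}|v|^2+4t^2|T^{-1}x|^2$ and $D_x(v)\le\Theta|v|\le\gamma|v|^2+\Theta^2/\gamma$. Hence the defect is finite, and
\begin{equation}
\label{equation:crude}
r(x)\le|T^{-1}x|^2+e^{2L}\Theta^2/\gamma.
\end{equation}

If $u:\R^d\to\R$ is such that $u(x)-\alpha|x|^2$ is concave then at every point $x$ there is a vector $p$ with $u(x+w)\le u(x)+\ip{p}{w}+\alpha|w|^2$ for all $w$. We call it a \emph{slope} of $u$ at $x$. The following two lemmas are the first two items of the plan. They are proved in Sections~\ref{section:random} and~\ref{section:correction}.

\begin{lemma}
\label{lemma:random}
Assume that $u:\R^d\to\R$ is bounded from below and $u(x)-\alpha|x|^2$ is concave. For $g\in\R^d$, let $x$ be a point of maximum of
\begin{equation}
\label{equation:functional}
V(x)-u(x)-\tfrac12|x-Tg|^2,
\end{equation}
and put
\[
y=T^{-1}x-g,\qquad s=\max_{F\text{ admissible}}\bigl(L^2|P_Fy|^2-\dim F\bigr)\ge0.
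\]
Then $x$ is a contact point and $Ty=\nabla V(x)-p$ for every slope $p$ of $u$ at $x$. If $g$ is a standard Gaussian vector then $x$ is almost surely unique, and $r(x)\le s$ with probability at least $0.9$.
\end{lemma}

\begin{lemma}
\label{lemma:correction}
One can assign a number $u(x)$ and a vector $p(x)$ to every contact point $x$ so that
\begin{align}
u(x')-u(x)-\ip{p(x)}{x'-x}&\le\alpha|x'-x|^2,\label{equation:correction1}\\
\ip{p(x)-\nabla V(x)}{v}&\le\alpha\bigl(|v|^2+W(x,v)\bigr)\label{equation:correction2}
\end{align}
for all contact points $x,x'$ and all eigenvectors $v$ of $T$.
\end{lemma}

Let us put them together.

\begin{lemma}
\label{lemma:contact}
There exists a contact point $x$ such that $|\ip{T^{-1}x}{a}|\le3\sqrt L\,|a|$ for all $a\in\mathcal A$.
\end{lemma}

\begin{proof}
Take $u$ and $p$ from Lemma~\ref{lemma:correction}. For an admissible $F\subset E_t$, substitute $v=\frac1{2\alpha}P_F(p(x)-\nabla V(x))$ in \eqref{equation:correction2}. As $4\alpha^2=L^{-3}$, this gives
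\begin{equation}
\label{equation:residual}
L^2\bigl|P_FT^{-1}(p(x)-\nabla V(x))\bigr|^2\le\dim F+\frac{r(x)}L.
\end{equation}
Write $|x|_T=|T^{-1}x|$. Summing \eqref{equation:residual} over $F=E_t$ and using \eqref{equation:crude}, we find a number $B$ such that
\[
|\nabla V(x)|_T\le B\quad\text{and}\quad|p(x)|_T\le B+|x|_T/L
\]
for all contact points $x$.

For a large $R$, let $X$ be the set of contact points with $|x|_T\le R$. It is nonempty by Lemma~\ref{lemma:random} applied to the zero function. The function $p$ is bounded on $X$, and so is $u$ by \eqref{equation:correction1}. Hence
\[
\bar u(x)=\inf_{x'\in X}\bigl(u(x')+\ip{p(x')}{x-x'}+\alpha|x-x'|^2\bigr)
\]
is bounded from below on $\R^d$, and $\bar u(x)-\alpha|x|^2$ is concave. By \eqref{equation:correction1}, at every $x\in X$ we have $\bar u(x)=u(x)$, and $p(x)$ is a slope of $\bar u$ there. Apply Lemma~\ref{lemma:random} to $\bar u$.

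We first check that $|g|\le R/2$ implies $x\in X$. Take a sequence of $x'\in X$ approaching the infimum in $\bar u(x)$ such that $x'\to x^*$ and $p(x')\to p^*$. Then $p^*+2\alpha(x-x^*)$ is a slope of $\bar u$ at $x$, so
\[
(1+2\alpha)x=Tg+\nabla V(x)-p^*+2\alpha x^*.
\]
Thus $|x|_T\le R/2+2B+R/L+2\alpha R\le R$ when $R$ is large.

If $R$ is large enough then, with positive probability, we simultaneously have $|g|\le R/2$, $r(x)\le s$, and $|\ip{g}{a}|\le2\sqrt L\,|a|$ for all $a\in\mathcal A$. Indeed, the last condition fails with probability at most $2e^{-L}$. Fix such a $g$. Since $x\in X$, we have $y=T^{-1}(\nabla V(x)-p(x))$, and \eqref{equation:residual} gives
\[
s\le\frac{r(x)}L\le\frac sL,\text{ and thus, } s=0.
\]
In particular, $|\ip{y}{P_ta}|\le|P_ta|/L$ for all $t$ and $a\in\mathcal A$. Summing over $t$ we get $|\ip{y}{a}|\le|a|$, and it remains to recall that $T^{-1}x=g+y$.
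\end{proof}

The last item of the plan is the standard empirical approximation, used for zonoids in \cite{blm1989}.

\begin{proof}[Proof of Theorem \ref{theorem:euclidean}]
Let $L=A\log N$, where $A$ is a large absolute constant, and let $c=c_0/(32A^6)$. Put $\theta_k=16\delta_k$ and $V=\sum\theta_k|\ell_k|$. By \eqref{equation:hypothesis}, the inequality \eqref{equation:small} holds with $\gamma/2$ in place of $\gamma$. In particular, \eqref{equation:theta} holds and $\Theta\le\gamma N$. Only the number of planks prevents us from using Lemma~\ref{lemma:contact}.

Choose $n'=\lceil N^{A/2}\rceil$ independent random indices $k_i$, each equal to $k$ with probability $\theta_k/\Theta$, and put
\[
\widetilde V=\frac{\Theta}{n'}\sum_{i=1}^{n'}|\ell_{k_i}|.
\]
For $\widetilde V$, the left-hand side of \eqref{equation:small} is the average of $n'$ independent quadratic forms on $E_t$ of Hilbert--Schmidt norm at most $\Theta$. Its expectation is the corresponding form for $V$, and the expected Hilbert--Schmidt distance between the two is at most $\Theta/\sqrt{n'}$. By Markov's inequality, $\widetilde V$ violates \eqref{equation:small} with probability at most $2LN^2/\sqrt{n'}$.

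Next, let $R=4\sqrt A\,N$ and $\eta=\frac1{8N^2}$. We also want
\begin{equation}
\label{equation:sampling}
\bigl|(V(x)-V(0))-(\widetilde V(x)-\widetilde V(0))\bigr|\le\eta\quad\text{whenever }|x|\le R.
\end{equation}
Both functions are $N$-Lipschitz, so it suffices to have the bound $\eta/2$ on an $\frac{\eta}{4N}$-net of the ball. By Hoeffding's inequality this fails with probability at most
\[
2\Bigl(1+\frac{8NR}{\eta}\Bigr)^N\exp\Bigl(-\frac{n'\eta^2}{8N^2R^2}\Bigr).
\]
If $A$ is large enough then, for all $N\ge2$, both probabilities are less than $\frac12$ and $n'+2N\le e^L$. Fix $\widetilde V$ satisfying \eqref{equation:small} and \eqref{equation:sampling}. Let $\mathcal A$ consist of the $h_{k_i}$, the $a_j$, and the standard basis. Lemma~\ref{lemma:contact} gives a contact point $x$ of $\widetilde V$ with $|\ip{T^{-1}x}{a}|\le3\sqrt L\,|a|$ for $a\in\mathcal A$. In particular, $|x|\le3\sqrt{dL}\le R-1$.

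Let $y$ maximize
\[
V(x+y)-V(x)-\ip{\nabla\widetilde V(x)}{y}-2|y|^2
\]
over the unit ball. This expression vanishes at the origin and is at most $2\eta-|y|^2$ by \eqref{equation:sampling}. Hence $|y|\le\frac1{2N}$ and $|T^{-1}y|\le\frac12$. By maximality, the second difference of $V$ satisfies $D_{x+y}(w)\le2|w|^2$ for $|w|\le\frac12$. Take $w=\theta_kh_k/4$, which is allowed by \eqref{equation:theta}, and keep only the $k^{\text{th}}$ term in \eqref{equation:difference}:
\[
\theta_k\Bigl(\frac{\theta_k}4-|\ell_k(x+y)|\Bigr)\le\frac{\theta_k^2}8,\text{ and thus, }|\ell_k(x+y)|\ge\frac{\theta_k}8>\delta_k.
\]
So $x+y$ lies in none of the planks, and $\xi=T^{-1}(x+y)$ satisfies $|\ip{\xi}{a_j}|\le4\sqrt L\,|a_j|$ for all $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:cube}]
Dilate the cube and the planks by the factor $C\sqrt{\log d}$. Theorem~\ref{theorem:euclidean}, with $T=I$, $N=d$, and the standard basis as the $a_j$, shows that the dilated planks violate \eqref{equation:hypothesis}.
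\end{proof}

\section{Proof of the lemma on random maxima}
\label{section:random}

We use the notation of Lemma~\ref{lemma:random} and start with its deterministic part. Put $G=Tg$. The maximum of \eqref{equation:functional} exists because $V$ is Lipschitz and $u$ is continuous and bounded from below. If $p$ is a slope of $u$ at $x$ then maximality gives
\[
V(x+w)\le V(x)+\ip{p+x-G}{w}+\bigl(\tfrac12+\alpha\bigr)|w|^2.
\]
Hence $x$ is a contact point and $Ty=x-G=\nabla V(x)-p$.

Put $\Phi(x)=V(x)-u(x)-\frac12|x|^2$ and $\kappa=1+2\alpha$. The point $x$ maximizes $\Phi+\ip{G}{\cdot}$, so it is a subgradient at $G$ of the convex function $G\mapsto\max(\Phi+\ip{G}{\cdot})$. Therefore, outside a set of measure zero, it is unique and depends on $g$ measurably. The convexity of $V$ and the definition of a slope give
\[
\Phi(x+w)\ge\Phi(x)-\ip{G}{w}-\tfrac{\kappa}2|w|^2.
\]
Let $x'$ correspond to another center $G'$. Comparing it with $x+w$ for $w=(G'-G)/\kappa$, we obtain
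\[
\Phi(x')+\ip{G'}{x'}\ge\Phi(x)+\ip{G'}{x}+\tfrac1{2\kappa}|G'-G|^2.
\]
Adding the same inequality with the two points interchanged yields
\begin{equation}
\label{equation:expanding}
\ip{x'-x}{G'-G}\ge\kappa^{-1}|G'-G|^2.
\end{equation}
This expansion property is the mechanism behind Jensen's lemma on maxima of semiconvex functions \cite[Lemma~A.3]{cil1992}. What matters for us is that it passes to projections onto subspaces.

Fix an eigenvalue $t$ and put $e_k=\Pi_th_k/|\Pi_th_k|$ whenever $\Pi_th_k\ne0$. Call a sequence of such indices $k_1,\dots,k_m$ \emph{transversal} if every $e_{k_i}$ is at distance at least $\frac12$ from the linear span of the previous ones.

\begin{claim}
\label{claim:transversal}
For a transversal sequence $k_1,\dots,k_m$ and positive $\rho_1,\dots,\rho_m$,
\[
\Prob\bigl(s\le m\text{ and }|\ell_{k_i}(x)|\le\rho_it|\Pi_th_{k_i}|\text{ for all }i\bigr)\le100^m\rho_1\cdots\rho_m.
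\]
\end{claim}

\begin{proof}
Let $U$ be the linear span of the vectors $P_{t'}h_{k_i}$ over all $i$ and all eigenvalues $t'$. It is $T$-invariant, contains the $h_{k_i}$, and is the orthogonal sum of at most $L$ admissible subspaces of dimension at most $m$ each. Put $g_U=P_Ug$ and $\xi_U=P_UT^{-1}x=g_U+P_Uy$. If $s\le m$ then $|P_Uy|^2\le2m/L$, and therefore
\begin{equation}
\label{equation:density}
|g_U|^2\ge\Bigl(1-\frac1L\Bigr)|\xi_U|^2-L|P_Uy|^2\ge\Bigl(1-\frac1L\Bigr)|\xi_U|^2-2m.
\end{equation}

Condition on the component of $g$ orthogonal to $U$. When $g'-g\in U$, we have $G'-G\in U$, and \eqref{equation:expanding} gives $|G'-G|\le\kappa|P_U(x'-x)|$. So the map $Tg_U\mapsto T\xi_U$ is injective and has a $\kappa$-Lipschitz inverse. The determinant of $T|_U$ cancels, and we get
\[
\int_U\phi(\xi_U)\,dg_U\le\kappa^{\dim U}\int_U\phi(\zeta)\,d\zeta
\]
for every Borel function $\phi\ge0$.

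Note that $\ell_{k_i}(x)=\ell_{k_i}(T\xi_U)$. Bounding the density of $g_U$ by means of \eqref{equation:density}, we see that the probability in the claim is at most
\[
e^m\,\kappa^{mL}\Bigl(1-\frac1L\Bigr)^{-mL/2}\,\Prob\bigl(|\ell_{k_i}(T\zeta)|\le\rho_it|\Pi_th_{k_i}|\text{ for all }i\bigr),
\]
where $\zeta$ is a centered Gaussian vector in $U$ with covariance $(1-1/L)^{-1}I$. The factor in front is at most $e^{3m}$.

Since $T^2\succeq(t/2)^2\Pi_t$, the covariance matrix of the variables $\ell_{k_i}(T\zeta)/(t|\Pi_th_{k_i}|)$ dominates one quarter of the Gram matrix of the $e_{k_i}$. By transversality its determinant is at least $16^{-m}$. Hence the joint density of these variables is at most $(4/\sqrt{2\pi})^m\le2^m$, and the last probability is at most $4^m\rho_1\cdots\rho_m$. It remains to note that $4e^3<100$.
\end{proof}

\begin{claim}
\label{claim:tail}
If $m$ is a positive integer and $v\in E_t$ is a fixed vector with $\gamma|v|^2\le t^2m$ then
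\[
\Prob\bigl(s\le m\text{ and }D_x(v)>C_1t^2m\bigr)\le e^{-10m}.
\]
\end{claim}

\begin{proof}
Consider only the indices with $\ip{h_k}{v}\ne0$, and put
\[
q_k=\theta_k|\ip{h_k}{v}|,\qquad\rho_k=\frac{|\ip{h_k}{v}|}{t|\Pi_th_k|}.
\]
By \eqref{equation:small},
\begin{equation}
\label{equation:mean}
\sum_kq_k\rho_k\le\gamma|v|^2\le t^2m.
\end{equation}
Let $J$ be the random set of indices with $\rho_k\le1$ and $|\ell_k(x)|\le|\ip{h_k}{v}|=\rho_kt|\Pi_th_k|$. The indices with $\rho_k>1$ contribute at most $t^2m$ to \eqref{equation:difference}, so
\[
D_x(v)\le t^2m+\sum_{k\in J}q_k.
\]

Let us show that $J$ cannot concentrate near a subspace of small dimension. Let $F$ be a subspace of the image of $\Pi_t$ with $\dim F\le m$, and let $w$ be $6t$ times a standard Gaussian vector in $F$. Keep $x$ fixed and average over $w$. If $k\in J$ and $e_k$ is at distance less than $\frac12$ from $F$ then $|P_Fe_k|\ge\frac12$, and so
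\[
\E_w|\ip{h_k}{w}|=6t\sqrt{2/\pi}\;|\Pi_th_k|\,|P_Fe_k|\ge2t|\Pi_th_k|.
\]
Consequently,
\[
\E_w\bigl(|\ip{h_k}{w}|-|\ell_k(x)|\bigr)_+\ge t|\Pi_th_k|\ge|\ip{h_k}{v}|.
\]
Since $x$ is a contact point, the sum of $q_k$ over such $k$ is at most $\E_wD_x(w)\le\E_w|w|^2\le36t^2m$.

Let $Z$ be the sum of $q_{k_1}\cdots q_{k_m}$ over all transversal sequences in $J$ of length $m$. If $D_x(v)>C_1t^2m$ then, choosing the indices one after another and using the previous paragraph, we get
\[
Z\ge\bigl((C_1-37)t^2m\bigr)^m=\bigl(100e^{10}t^2m\bigr)^m.
\]
On the other hand, Claim~\ref{claim:transversal} and \eqref{equation:mean} give $\E\bigl(Z\,\mathbf 1_{\{s\le m\}}\bigr)\le(100t^2m)^m$. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:random}]
Only the bound on the defect remains. For every admissible $F\subset E_t$ of dimension $j\ge1$, fix a $\frac12$-net of its unit sphere with at most $5^j$ points. The convex hull of the net contains the ball of radius $\frac12$ in $F$. Apply Claim~\ref{claim:tail} to all integers $m\ge Lj$ and all points of the net multiplied by $t\sqrt{m/\gamma}$. Also, the identity $\E e^{|P_Fg|^2/4}=2^{j/2}$ shows that $|P_Fg|^2>16Lj$ has probability at most $2^{j/2}e^{-4Lj}$. The total probability of all these exceptional events is at most
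\[
\sum_{j\ge1}e^{2Lj}\bigl(2\cdot5^je^{-10Lj}+2^{j/2}e^{-4Lj}\bigr)<0.1.
\]

Assume that none of them occurs. Take a nonzero $v\in E_t$ and an admissible $F\ni v$ of dimension $j=\rk v$. Then
\[
|P_FT^{-1}x|^2\le2|P_Fg|^2+2|P_Fy|^2\le34(Lj+s),
\]
and hence
\[
|\ip{x}{v}|\le t\,|P_FT^{-1}x|\,|v|\le\tfrac1{16}|v|^2+136\,t^2(Lj+s).
\]
Next, let $m=\lceil\max\{Lj,\,s,\,4\gamma|v|^2/t^2\}\rceil$. Then $s\le m$, and $v$ lies in the convex hull of the net multiplied by $t\sqrt{m/\gamma}$. By the convexity of $D_x$,
\[
D_x(v)\le C_1t^2m\le8C_1\bigl(\gamma|v|^2+t^2(Lj+s)\bigr).
\]
These are \eqref{equation:defect1} and \eqref{equation:defect2} with $s$ in place of $r(x)$. Thus $r(x)\le s$.
\end{proof}

\section{Proof of the correction lemma}
\label{section:correction}

Lemma~\ref{lemma:correction} asks for a solution of a system of linear inequalities, and an obstruction to it turns out to be a stationary Markov chain. Markov chains arise in a similar way in Ball's work on the extension of Lipschitz maps \cite{ball1992}. Our chains are not reversible, and we treat them by a dyadic decomposition of time, as in the classical Rademacher--Menshov theorem.

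First, we relate the gradients at two contact points to the second difference.

\begin{claim}
\label{claim:two-points}
For contact points $x,x'$, a vector $v\in E_t$, and $\epsilon>0$,
\[
|\ip{\nabla V(x')-\nabla V(x)}{v}|\le\epsilon|x'-x|^2+\frac{2C_0\gamma}{\epsilon}|v|^2+2C_0\epsilon\,W(x,v).
\]
\end{claim}

\begin{proof}
By convexity and the contact condition at $x'$,
\[
V(x+w)\ge V(x')+\ip{\nabla V(x')}{x+w-x'}\ge V(x)+\ip{\nabla V(x')}{w}-|x'-x|^2.
\]
Adding $V(x-w)\ge V(x)-\ip{\nabla V(x)}{w}$, we obtain
\[
\ip{\nabla V(x')-\nabla V(x)}{w}\le|x'-x|^2+2D_x(w).
\]
Now take $w=\pm v/\epsilon$ and use \eqref{equation:defect2}.
\end{proof}

Assume that the system \eqref{equation:correction1}, \eqref{equation:correction2} has no solution. We may normalize $u$ to vanish at one contact point. Then, for every $x$, finitely many of the inequalities confine $(u(x),p(x))$ to a compact set. By Tychonoff's theorem, some finite subsystem has no solution. The Farkas lemma provides finitely supported weights $\pi(x,x')\ge0$ and $\mu(x,v)\ge0$, where $x\ne x'$ are contact points and $v\ne0$ is an eigenvector of $T$, such that for every $x$
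\begin{equation}
\label{equation:balance}
\sum_{x'}\pi(x,x')=\sum_{x'}\pi(x',x),\qquad\sum_{x'}\pi(x,x')(x'-x)=\sum_v\mu(x,v)\,v,
\end{equation}
and
\begin{equation}
\label{equation:farkas}
-\sum_{x,v}\mu(x,v)\ip{\nabla V(x)}{v}>\alpha\sum_{x,x'}\pi(x,x')|x'-x|^2+\alpha\sum_{x,v}\mu(x,v)\bigl(|v|^2+W(x,v)\bigr).
\end{equation}
Consider the directed graph on the points involved, whose edges are the pairs with $\pi(x,x')>0$. By the first equation in \eqref{equation:balance}, its connected components are strongly connected. Each component satisfies \eqref{equation:balance}, and one of them satisfies \eqref{equation:farkas}. Keep only this component and normalize the sum of all the weights $\pi$ and $\mu$ to be $1$.

Define a Markov chain as follows. From a point $x$ it either \emph{jumps} to $x'$, or stays at $x$ and \emph{emits} the vector $v$, with probabilities proportional to $\pi(x,x')$ and $\mu(x,v)$ respectively. Let $x_i$ be the position after the $i^{\text{th}}$ step and $v_i$ the vector emitted at this step, with $v_i=0$ for a jump. By the second equation in \eqref{equation:balance}, the vectors
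\[
x_i-x_{i-1}-v_i
\]
are martingale differences. Define the \emph{cost} of a step at the eigenvalue $t$ by
\[
\sigma_i^t=|P_t(x_i-x_{i-1})|^2+|P_tv_i|^2+W(x_i,P_tv_i).
\]
The next claim says that neither the chain nor the sum of the emitted vectors moves faster than a diffusion.

\begin{claim}
\label{claim:diffusion}
For any initial distribution, any stopping time $\tau\ge1$ with finite mean, and any eigenvalue $t$,
\[
\E|P_t(x_\tau-x_0)|^2+\E\Bigl|\sum_{i=1}^{\tau}P_tv_i\Bigr|^2\le C_2\,\E\sum_{i=1}^{\tau}\sigma_i^t,
\]
where $C_2$ is an absolute constant.
\end{claim}

\begin{proof}
Write $\bar x_i=P_tx_i$, $\bar v_i=P_tv_i$, and $Q=\E\sum_{i\le\tau}\sigma_i^t$. The martingale differences $\bar x_i-\bar x_{i-1}-\bar v_i$ are bounded and have squared norm at most $\sigma_i^t$. Hence their sum between any two ordered stopping times not exceeding $\tau$ has second moment at most $Q$.

Let $\tau'$ be the minimum of $\tau$ and the first $i\ge1$ with $\bar v_i\ne0$. Then $\sum_{i\le\tau'}\bar v_i=\bar v_{\tau'}$, so
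\[
\E|\bar v_{\tau'}|^2\le Q\quad\text{and}\quad\E|\bar x_{\tau'}-\bar x_0|^2\le4Q.
\]
It remains to bound the second moments of $Y=\bar x_\tau-\bar x_{\tau'}$ and $S=\sum_{\tau'<i\le\tau}\bar v_i$. We know that $\E|S|^2\le2\E|Y|^2+2Q$. Expanding $|Y|^2$ step by step and dropping the martingale terms, we get
\[
\E|Y|^2=\E\sum_{\tau'<i\le\tau}\bigl(|\bar x_i-\bar x_{i-1}|^2+2\ip{x_{i-1}}{\bar v_i}\bigr)-2\,\E\ip{x_{\tau'}}{S}.
\]
If $\bar v_i\ne0$ then $x_{i-1}=x_i$. So by \eqref{equation:defect1} the $i^{\text{th}}$ summand is at most $2C_0\sigma_i^t$. If $S\ne0$ then $\bar v_{\tau'}\ne0$, and the subadditivity of $\rk$ gives
\[
W(x_{\tau'},S)\le\sum_{\tau'\le i\le\tau}W(x_i,\bar v_i)\le\sum_{i\le\tau}\sigma_i^t.
\]
Applying \eqref{equation:defect1} to $x_{\tau'}$ and $S$, we arrive at
\[
\E|Y|^2\le4C_0Q+\tfrac18\E|S|^2\le\bigl(4C_0+\tfrac14\bigr)Q+\tfrac14\E|Y|^2.
\]
Since $Y$ is bounded, the claim follows.
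\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:correction}]
We derive a contradiction from the existence of the chain. Its possible steps, that is, the pairs $(x,x')$ and $(x,v)$ of positive weight, themselves form an irreducible finite Markov chain. By the first equation in \eqref{equation:balance}, the weights $\pi$ and $\mu$ are its stationary distribution. From here on $\E$ and $\Prob$ refer to the stationary chain. Put $\Gamma_t=\E\sigma_1^t$ and $\Gamma=\sum_t\Gamma_t$. Then \eqref{equation:farkas} implies
\begin{equation}
\label{equation:obstruction}
\bigl|\E\ip{\nabla V(x_1)}{v_1}\bigr|>\alpha\Gamma.
\end{equation}

Fix $t$ such that $\beta=\Prob(P_tv_1\ne0)$ is positive. Let $\E'$ refer to the stationary chain conditioned on emitting a vector of $E_t$ at step $0$, and let $0=\tau_0<\tau_1<\cdots$ be the steps at which vectors of $E_t$ are emitted. We use two standard facts on the returns of an irreducible finite chain to a set of states. Under $\E'$ the blocks of steps $(\tau_{j-1},\tau_j]$ form a stationary sequence, and Kac's formula
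\[
\beta\,\E'\sum_{i=1}^{\tau_1}f(i^{\text{th}}\text{ step})=\E f(\text{first step})
\]
holds for every function $f$.

Put
\[
z_n=\nabla V(x_{\tau_n}),\qquad S_n=v_{\tau_1}+\dots+v_{\tau_n},\qquad A_n=\frac{\beta}n\,\E'\ip{z_n}{S_n}.
\]
By Kac's formula, $A_1=\E\ip{\nabla V(x_1)}{P_tv_1}$. By stationarity, $\E'\ip{z_{2n}}{S_{2n}-S_n}=\E'\ip{z_n}{S_n}$, and therefore
\[
A_{2n}-A_n=\frac{\beta}{2n}\,\E'\ip{z_{2n}-z_n}{S_n}.
\]
Apply Claim~\ref{claim:diffusion} with $\tau=\tau_n$ to every eigenvalue. Together with stationarity and Kac's formula, it gives
\[
\beta\,\E'|x_{\tau_{2n}}-x_{\tau_n}|^2\le C_2n\Gamma,\qquad\beta\,\E'|S_n|^2\le C_2n\Gamma_t.
\]
Also, $W(x_{\tau_n},S_n)\le\sum_{j=1}^nW(x_{\tau_j},v_{\tau_j})$, so $\beta\,\E'W(x_{\tau_n},S_n)\le n\Gamma_t$. Now Claim~\ref{claim:two-points} with $x=x_{\tau_n}$, $x'=x_{\tau_{2n}}$, and $v=S_n$ shows that
\begin{equation}
\label{equation:doubling}
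|A_{2n}-A_n|\le C_3\Bigl(\epsilon\Gamma+\frac{\gamma}{\epsilon}\Gamma_t\Bigr)
\end{equation}
for all $n$ and all $\epsilon>0$, with an absolute constant $C_3$.

For large $n$ we estimate $A_n$ directly. Every emission of a vector of $E_t$ costs at least $t^2\ge e^{-2L}$, so $\beta\le e^{2L}\Gamma_t$. As $|z_n|\le\Theta\le e^L$,
\[
|A_n|\le\frac{\beta e^L}n\bigl(\E'|S_n|^2\bigr)^{1/2}\le e^L\Bigl(\frac{C_2\beta\Gamma_t}n\Bigr)^{1/2}\le e^{2L}\Bigl(\frac{C_2}n\Bigr)^{1/2}\Gamma_t.
\]
This is at most $\alpha\Gamma_t/2$ for some $n=2^j$ with $j\le C_4L$, where $C_4$ is absolute. Summing \eqref{equation:doubling} over the smaller powers of two, we obtain
\[
\bigl|\E\ip{\nabla V(x_1)}{P_tv_1}\bigr|\le C_3C_4L\Bigl(\epsilon\Gamma+\frac{\gamma}{\epsilon}\Gamma_t\Bigr)+\frac{\alpha}2\Gamma_t.
\]
The same inequality holds trivially when $\beta=0$. Sum it over the at most $L$ eigenvalues and take $\epsilon=\sqrt{\gamma/L}$:
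\[
\bigl|\E\ip{\nabla V(x_1)}{v_1}\bigr|\le\Bigl(2C_3C_4L^{3/2}\sqrt{\gamma}+\frac{\alpha}2\Bigr)\Gamma=\Bigl(4C_3C_4\sqrt{c_0}+\frac12\Bigr)\alpha\Gamma.
\]
None of $C_0,\dots,C_4$ depends on $c_0$. Choosing $c_0\in(0,1)$ with $8C_3C_4\sqrt{c_0}\le1$, we contradict \eqref{equation:obstruction}.
\end{proof}

\end{document}
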